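# One-Way Functions from Barely Secure Protocols with Any Number of Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A zero-knowledge protocol is nontrivial if its completeness, soundness and zero-knowledge errors sum to less than one. Recent work shows that, under worst-case hardness of NP, nontrivial protocols for NP imply one-way functions if they use public coins and a constant number of rounds. We remove both restrictions for all constant errors: the implication holds for private-coin, honest-verifier arguments with any polynomial number of rounds. For constant-round protocols, we also remove the public-coin restriction when the sum is only inverse-polynomially below one. The same method shows that coin flipping with bias $\frac12-\frac1{\mathrm{poly}(n)}$ implies one-way functions if it is secure against attackers of size $n^{O(\log n)}$. Our attacks run a few iterations of a numerical method on the exponentially large tree of transcripts, and evaluate the iterates recursively, only where they are needed.

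## 1. Introduction

We study two-party protocols whose guarantees are barely better than nothing, and ask whether they can exist without one-way functions (OWFs). If OWFs do not exist, one can cut an efficiently generated transcript at any point and sample a continuation from nearly the correct conditional law. The task is to turn this sampler into an attack. A crude attack refutes a strong guarantee. Refuting a weak one takes a nearly optimal attack, and finding it is a planning problem on an exponentially large tree. We treat two instances.

- **Zero knowledge (ZK).** Let $\epsilon_c,\epsilon_s,\epsilon_z$ be the completeness, soundness and ZK errors of a protocol for an NP language. Errors with $\epsilon_c+\epsilon_s+\epsilon_z=1$ are achievable unconditionally: the verifier rejects outright with probability $\epsilon_c$, accepts outright with probability $\epsilon_s$, and otherwise asks for the witness. Does every improvement on this require OWFs?
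- **Coin flipping.** Two parties with opposite preferences generate a common bit, and neither should be able to obtain its preferred outcome with probability above $1-\epsilon$. How small can $\epsilon$ be while still implying OWFs?

To our knowledge, every earlier answer for interactive ZK requires either (1) errors well below the threshold, typically shrinking with the number of rounds, or (2) public coins and a constant number of rounds. Our main question is whether both requirements can be dropped. We show that they can, for all constant errors.

**Motivating examples.** The classical reduction decides membership by playing against the verifier while imitating the simulator. Two examples show why more is needed.

**Example 1.** The verifier tosses a fair coin. On heads it demands a witness. On tails it demands a message that, on yes-instances, can be produced without one. The simulator always reports tails, and then outputs a valid or an invalid message with equal probability. Here $\epsilon_c=0$ and $\epsilon_z=\frac12$. Suppose we are promised only that $\epsilon_s=\frac13$. The imitating prover wins with probability $\frac14$, which proves nothing. A prover who draws many simulated messages and sends the best wins with probability nearly $\frac12$, which suffices.

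**Example 2.** Now let $k$ further rounds follow tails, and let the quality of each message depend on how well the later rounds are played. Taking the best of $M$ samples in every round costs $M^{\Theta(k)}$, which is polynomial only for constant $k$. With private coins, we also cannot sample the true verifier's next message from a partial transcript.

**What has to be computed?** An attacker does not need a table of its strategy. It needs its next move at the nodes it actually visits. Cetin, Chen and Goldberg (2025) exploit this in online stochastic packing. They define a gradient method on the entire scenario tree, and compute one coordinate of an iterate by conditional simulation and recursive calls to the preceding iterate. The recursion depth is then the number of iterations, rather than the horizon. We apply this idea to transcripts.

For ZK, a good strategy is not enough. We must compare it with the honest prover, about whom we know only that efficient tests cannot separate it well from the simulator. So we also compute a *test*. Simulated views rarely fail it, and no prover can beat our strategy by much on the views that pass it.

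**Algorithmic intuition.** We replace each party's maximum or minimum by a soft version, weighted by the simulator's probabilities. When all payoffs are zero, the value of this smoothed game is zero. We raise the payoffs in small increments and take one Newton step after each. A Newton step is an expectation along a single random path, so it can be sampled. Its error along the *whole* path is controlled by the variance of a martingale, so the number of steps does not depend on the number of rounds. The resulting value function supplies both the strategy and the test.

### 1.1. Literature review

Ostrovsky (1991) and Ostrovsky and Wigderson (1993) derived OWFs from ZK for languages that are hard on average. Hirahara and Nanashima (2024) showed that worst-case hardness suffices when all of NP has ZK protocols; see also Liu, Mazor and Pass (2024). Our last step, in Appendix 9.4, is their argument.

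For large errors, Chakraborty, Hulett and Khurana (2025) treated noninteractive protocols with $\epsilon_z+\sqrt{\epsilon_s}<1$. Chakraborty, Hulett, Khurana and Tomer (2026) reached the sharp threshold for noninteractive protocols and for constant-round public-coin protocols. Chatterjee, Li and Vasudevan (2026) also obtained the noninteractive result, and treated $k$-round public-coin protocols with $\epsilon_c+\epsilon_s+(2k-1)\epsilon_z<1$.

For coin flipping, OWFs are known to follow from negligible bias (Impagliazzo and Luby 1989), from constant-round protocols with $\epsilon\ge1/\mathrm{poly}(n)$ (Maji, Prabhakaran and Sahai 2010), and from strong coin flipping with bias about $0.207$ (Haitner and Omri 2011). Berman, Haitner and Tentes (2018) handled every constant $\epsilon$ and left vanishing $\epsilon$ open. Their attack is also recursive, with depth roughly $1/\epsilon$. Ours has depth $O(\log(1/\epsilon))$.

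On-the-fly evaluation was developed by Cetin et al. (2025) and, independently, by Zhang and Jaillet (2025). We also borrow several familiar tools. Grill et al. (2019) use smoothness to plan by sampling in entropy-regularized games. The identification of policy iteration with Newton's method is classical (Puterman and Brumelle 1979). Our test is inspired by martingale duality (Rogers 2002; Haugh and Kogan 2004). The constant-round case uses sparse sampling (Kearns, Mansour and Ng 2002).

### 1.2. Outline of paper

Section 2 gives definitions, and Section 3 states the results. Section 4 solves the smoothed game, and Section 5 extracts a strategy and a test from the solution. Sections 6 and 7 treat ZK and coin flipping. Section 8 concludes, and Section 9 contains the deferred proofs.

## 2. Problem setup

### 2.1. Problem formulation

Adversaries are probabilistic circuits. A polynomial-time function is *one-way* if no polynomial-size family inverts it with inverse-polynomial probability on infinitely many input lengths. The class $\mathrm{ioP/poly}$ consists of the languages that some polynomial-size family decides on infinitely many lengths. We pad all messages to fixed lengths, so each position in a transcript has a fixed sender.

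**Zero knowledge.** A protocol for $L$ consists of a prover, a polynomial-time verifier with private coins, and a polynomial-time simulator $\mathrm{Sim}$. The honest prover may hold a witness and need not be efficient. A *view* is the transcript followed by the verifier's coins. The protocol has errors $(\epsilon_c,\epsilon_s,\epsilon_z)$ if, for every polynomial $p$ and all sufficiently large $n=|x|$:

- For $x\in L$, the verifier accepts the honest prover with probability at least $1-\epsilon_c$.
- For $x\notin L$, it accepts each prover of size $p(n)$ with probability at most $\epsilon_s$.
- For $x\in L$, no circuit of size $p(n)$ distinguishes the honest view from $\mathrm{Sim}(x)$ with advantage above $\epsilon_z$.

The errors may depend on $n$.

**Assumption 1 (Nontrivial errors).** We have $\epsilon_c+\epsilon_s+\epsilon_z\le1-\delta$, where either (a) $\delta>0$ is a constant, or (b) $\delta$ is inverse polynomial and the number of messages is constant.

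**Coin flipping.** Polynomial-time parties $\mathsf A$ and $\mathsf B$ receive $1^n$ and, when honest, always output the same bit. The protocol is *$\epsilon$-secure against size $s$* if two conditions hold for all large $n$. No circuit of size $s(n)$ playing $\mathsf A$ makes $\mathsf B$ output 1 with probability above $1-\epsilon$. No such circuit playing $\mathsf B$ makes $\mathsf A$ output 0 with probability above $1-\epsilon$. This is weak coin flipping with bias $\frac12-\epsilon$.

### 2.2. Computational model

An *efficient family* $\{F_x\}$ is a family of functions on $\mathrm{poly}(|x|)$ bits, computable in polynomial time given $x$. We use two standard black-box reductions. Both hold separately for each $x$, with $n=|x|$.

**Fact 1 (Yao 1982; Impagliazzo and Luby 1989).** For every efficient family $\{g_x\}$ and inverse polynomial $\xi$, there is an efficient family $\{F_x\}$ with the following property. For every polynomial $p$ there is a polynomial-time oracle algorithm that, given $x$ and any oracle inverting $F_x$ with probability at least $1/p(n)$, maps $g_x(s)$ to a string $s'$ such that $(g_x(s),s')$ is within statistical distance $\xi$ of $(g_x(s),s)$, for uniform $s$.

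**Fact 2 (Håstad, Impagliazzo, Levin and Luby 1999).** For every efficient family $\{F_x\}$, there is an efficient family $G_x:\{0,1\}^{\ell(n)}\to\{0,1\}^{\ell(n)+2n}$ with the following property. For every polynomial $p$ there is a polynomial-time oracle algorithm that, given $x$ and any oracle distinguishing the output of $G_x$ from uniform with advantage at least $1/p(n)$, inverts $F_x$ with inverse-polynomial probability.

A *model* is a law $q$ on $\{0,1\}^m$ given by a circuit for its next-bit probabilities $q(\cdot\mid h)\in(0,1)$. Our attacks use an inverter only to build a model. The next lemma is proved in Appendix 9.1.

**Lemma 1.** Let $\mu=\mu_x$ be a law on $\{0,1\}^m$ samplable in polynomial time from $x$, and let $\xi$ be inverse polynomial. There is an efficient family $\{F_x\}$ such that, for every polynomial $p$, some randomized polynomial-time procedure maps $x$ and any circuit $I$ to a model $q$, with the following guarantee. If $I$ inverts $F_x$ with probability at least $1/p(n)$, then with probability at least $.99$,
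$$
\mathrm{TV}(\mu,q)\le\sum_{t=0}^{m-1}\mathbb E^\mu\big|q(1\mid h_t)-\mu(1\mid h_t)\big|\le\xi, \tag{1}
$$
where $h_t$ is the prefix of length $t$.

We write exponentials and logarithms as exact operations. The estimates below have enough slack for them to be computed to polynomially many bits.

## 3. Main results and proof outline

### 3.1. Main results

**Theorem 1.** Suppose $\mathrm{NP}\not\subseteq\mathrm{ioP/poly}$, and every language in NP has a protocol satisfying Assumption 1. Then one-way functions exist.

**Theorem 2.** There is an absolute constant $c_0$ such that the following holds. Let $\epsilon\in(0,\frac12]$ be at least inverse polynomial, and put $\lambda=\lceil\log_2(2/\epsilon)\rceil$. Suppose a coin-flipping protocol exchanges $m$ bits and, for every polynomial $p$, is $\epsilon$-secure against size $p(n)\,(m\lambda)^{c_0\lambda}$. Then one-way functions exist. In particular, security against size $n^{O(\log n)}$ suffices for every inverse-polynomial $\epsilon$.

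### 3.2. Discussion of the guarantees and their limitations

For constant errors, Theorem 1 is a complete answer. It places no condition on the rounds or the coins, and the threshold 1 is sharp. OWFs yield ZK proofs for NP with negligible errors (Goldreich, Micali and Wigderson 1991, with commitments from OWFs). So, under the same hardness assumption, any nontrivial constant errors can be made negligible.

Two cases remain open. Theorem 1 does not cover protocols that have both a superconstant number of rounds and a vanishing gap $\delta$, because our reduction has exponent $\mathrm{poly}(1/\delta)$. Theorem 2 does not settle the question of Berman et al. under merely polynomial security, since for $\epsilon=1/\mathrm{poly}(n)$ it assumes quasi-polynomial security. For constant-round coin flipping, the result of Maji et al. remains stronger.

### 3.3. Proof outline

First, Theorem 3 computes an approximate value function for a smoothed game on any model, with recursion depth independent of $m$. Second, Theorem 4 uses the one-player case to produce a strategy and a test. Third, Proposition 1 applies this to a model of the ZK simulator. There we account for private coins through a likelihood ratio in the payoff, so the true verifier's conditional law is never sampled. Finally, the two-player case of Theorem 3 gives the coin-flipping attack.

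## 4. On-the-fly algorithm for the smoothed game

### 4.1. Additional definitions and notation

Fix a model $q$. The nodes of the tree are the strings of length at most $m$. Each internal node $h$ has a label $\sigma(h)\in\{+1,-1,0\}$, for maximizer, minimizer or chance. Each leaf $\omega$ has a payoff $\varphi(\omega)\in[0,1]$. We use $c$ for a child of $h$.

- For transition probabilities $\pi$, $\mathbb E_h^\pi$ denotes expectation over a path from $h$ to a leaf. We omit $h$ when it is the root $\varnothing$.
- For a function $w$ on internal nodes, $\Sigma w$ is its sum along the path, including the starting node. We set $\|w\|_\pi=\max_h\mathbb E_h^\pi\,\Sigma|w|$. In particular, $|w(h)|\le\|w\|_\pi$.
- For a function $u$ on nodes, and $\sigma=\sigma(h)$, let
$$
Bu(h)=\begin{cases}\sigma\ln\sum_c q(c\mid h)\,e^{\sigma u(c)},&\sigma=\pm1,\\ \sum_c q(c\mid h)\,u(c),&\sigma=0.\end{cases}
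$$
- The *residual* of $u$ is $r_u=Bu-u$.
- The *tilted transitions* are $\pi_u(c\mid h)=q(c\mid h)\exp\big(\sigma(h)\,(u(c)-Bu(h))\big)$. They sum to one, and they equal $q$ at chance nodes.

### 4.2. The algorithm and its analysis

**Theorem 3.** Let $0<\eta\le\frac1{32}$, let $J$ be a positive integer, and put $\beta=\eta J$. A random seed of length $\mathrm{poly}(m,J,1/\eta)$ determines a function $u$ on the nodes. Each value of $u$ can be computed with $(m\eta^{-1}\log_2(2J))^{O(J)}$ operations and evaluations of $q,\sigma,\varphi$. With probability at least $.99$:

(a) $u=\beta\varphi$ on the leaves;

(b) $\|r_u\|_{\pi_u}\le6\eta^2$;

(c) $u\ge-7\eta\beta$ everywhere.

We first describe the iteration on the whole tree. Start from $u_0=0$. Given $u_j$, with residual $r_j$ and tilted transitions $\pi_j$, the Newton correction is
$$
d_j(h)=\mathbb E_h^{\pi_j}\big[\eta\varphi+\Sigma r_j\big]. \tag{2}
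$$
Put $\zeta=\eta^2/m$. Call an estimate $\hat d_j$ *accurate* if it equals $\eta\varphi$ on the leaves and is within $\zeta$ of $d_j$ elsewhere. The next iterate is $u_{j+1}=u_j+\hat d_j$.

The analysis uses Khasminskii's (1959) moment bound together with the entropy inequality. A proof is in Appendix 9.2.

**Lemma 2.** Suppose $\|w\|_\pi\le\gamma$ with $\gamma>0$, and let $S=\Sigma|w|$. For every node $h$ and every law $\nu$ on paths from $h$,
$$
\mathbb E_h^\pi S^2\le2\gamma^2,\qquad \mathbb E_h^\pi e^{S/(2\gamma)}\le2,\qquad \mathbb E_h^\nu S\le2\gamma\big(\mathrm{KL}(\nu\,\|\,\pi)+1\big),
$$
where the divergence is between the laws of paths from $h$.

The main step is that the residual bound is preserved, whatever the depth of the tree.

**Lemma 3.** If $\|r_j\|_{\pi_j}\le6\eta^2$ and $\hat d_j$ is accurate, then $\|r_{j+1}\|_{\pi_{j+1}}\le6\eta^2$ and $\hat d_j\ge-7\eta^2$.

*Proof of Lemma 3.* Drop the index $j$, and use primes for $j+1$. By (2),
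$$-7\eta^2\le\hat d\le\eta+7\eta^2\le\tfrac1{16}.$$
At an internal node $h$, let $\mathbb E_c$ and $\mathrm{Var}_c$ refer to a child drawn from $\pi(\cdot\mid h)$. Define
$$
\hat r(h)=\hat d(h)-\mathbb E_c\hat d(c),\qquad v(h)=\mathrm{Var}_c\,\hat d(c),\qquad Z=\sigma(h)\big(\hat d(c)-\mathbb E_c\hat d(c)\big).
$$
Since $d(h)=r(h)+\mathbb E_c d(c)$, we have $|\hat r-r|\le2\zeta$. Also $\mathbb E_cZ=0$ and $|Z|\le\frac18$.

*One node.* The definitions of $B$ and of the tilted transitions give, for each of the three labels,
$$
r'(h)=r(h)-\hat r(h)+\sigma(h)\ln\mathbb E_ce^Z,\qquad \frac{\pi'(c\mid h)}{\pi(c\mid h)}=\frac{e^Z}{\mathbb E_ce^Z}.
$$
From $1+z\le e^z\le1+z+z^2$ for $|z|\le1$, we get $1\le\mathbb E_ce^Z\le1+v(h)$. Hence
$$
|r'(h)|\le v(h)+2\zeta. \tag{3}
$$
Bounding KL divergence by $\chi^2$ divergence,
$$
\mathrm{KL}\big(\pi'(\cdot\mid h)\,\|\,\pi(\cdot\mid h)\big)\le\mathrm{Var}_c\,e^Z\le\mathbb E_c(e^Z-1)^2\le2v(h). \tag{4}
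$$

*Summing under $\pi$.* Start a $\pi$-path at any node $h$. The value of $\hat d$ at the current node, plus the sum of $\hat r$ over the earlier nodes, is a martingale. Its conditional variances are the values of $v$, and its terminal value is $\eta\varphi+\Sigma\hat r$. Moreover,
$$\|\hat r\|_\pi\le6\eta^2+2m\zeta=8\eta^2\le\eta/4.$$
Lemma 2 therefore gives
$$
\mathbb E_h^\pi\Sigma v=\mathrm{Var}\big(\eta\varphi+\Sigma\hat r\big)\le2\cdot\frac{\eta^2}4+2\cdot2\Big(\frac\eta4\Big)^2\le\eta^2.
$$
Thus $\|v\|_\pi\le\eta^2$.

*Passing to $\pi'$.* Let $y=\mathbb E_h^{\pi'}\Sigma v$. By (4) and the chain rule, the path laws from $h$ satisfy $\mathrm{KL}(\pi'\|\pi)\le2y$. Lemma 2 gives $y\le2\eta^2(2y+1)$, so $y\le4\eta^2$. By (3), $\mathbb E_h^{\pi'}\Sigma|r'|\le4\eta^2+2m\zeta=6\eta^2$. ∎

We now evaluate the iteration on the fly. Let
$$M=\big\lceil2m^2\zeta^{-2}\ln(100J\cdot2^{m+1})\big\rceil.$$
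The seed consists of independent $M\times m$ arrays $\Xi_1,\dots,\Xi_J$ of uniform random numbers. All nodes share these arrays, so repeated calls are consistent.

> **Algorithm $\mathrm R(h,j)$, returning $u_j(h)$**
>
> 1. If $j=0$, return 0. If $h$ is a leaf, return $j\eta\varphi(h)$.
> 2. With each row of $\Xi_j$, generate a $\pi_{j-1}$-path from $h$ and record $\eta\varphi+\Sigma r_{j-1}$. Obtain the transitions and residuals by calling $\mathrm R(\cdot,j-1)$ on each visited node and its children.
> 3. Let $\hat d_{j-1}(h)$ be the average of the $M$ records, truncated to $[-1,1]$.
> 4. Return $\mathrm R(h,j-1)+\hat d_{j-1}(h)$.

*Proof of Theorem 3.* Take $u=u_J$. A call at level $j$ makes $O(Mm)$ calls at level $j-1$, which gives the cost. Property (a) holds by construction, and $r_0=0$.

Condition on $\Xi_1,\dots,\Xi_j$, and suppose $\|r_j\|_{\pi_j}\le6\eta^2$. At any fixed node $h$, the $M$ records generated from $\Xi_{j+1}$ are independent, have mean $d_j(h)$, and lie in $[-m,m]$. Truncation cannot increase the error, because $|d_j|\le1$. By Hoeffding's inequality and a union bound over the fewer than $2^m$ internal nodes, $\hat d_j$ is accurate except with probability $1/(100J)$. Induction with Lemma 3 gives (b), and also $u_J\ge-7\eta^2J$, which is (c). ∎

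## 5. On-the-fly algorithm for a strategy and a test

Now suppose that some positions belong to a single player and the others to chance. A *strategy* is a choice of transition probabilities that agrees with $q$ at the chance positions.

**Theorem 4.** Let $\theta\in(0,\frac12)$. A random seed determines a strategy $\hat\pi$ and a set $Y$ of leaves such that, with probability at least $.99$,
$$
q(Y)\le\theta\qquad\text{and}\qquad\mathbb E^{\pi}[\varphi\mathbf 1_{Y^c}]\le\mathbb E^{\hat\pi}[\varphi]+\theta\quad\text{for every strategy }\pi. \tag{5}
$$
Drawing the seed, making a move of $\hat\pi$, and testing membership in $Y$ can each be done with $(m/\theta)^{\mathrm{poly}(1/\theta)}$ operations and evaluations of $q$ and $\varphi$. If the positions form $k$ consecutive blocks, each with a single owner, the same holds with cost $(m/\theta)^{O(k)}$.

The competing strategy $\pi$ is unrestricted. It may be inefficient, and it may use moves that have exponentially small probability under $q$. We prove the first cost bound here and defer the second to Appendix 9.3.

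*Proof of Theorem 4, first bound.* Set
$$
\Lambda=1+\ln(2/\theta),\qquad\beta=\lceil2(\Lambda+1)/\theta\rceil,\qquad\eta=\lceil100\beta/\theta\rceil^{-1},\qquad\gamma=6\eta^2.
$$
Apply Theorem 3 with $J=\beta/\eta=\mathrm{poly}(1/\theta)$, labelling the player's nodes $+1$ and the others $0$. Assume its conclusions hold, and let $\hat\pi=\pi_u$ and $r=r_u$. Along a path $h_0,\dots,h_m$ from the root, define
$$
a_t=\prod_{s<t}\frac{\hat\pi(h_{s+1}\mid h_s)}{q(h_{s+1}\mid h_s)},\qquad \Gamma_t=\ln a_t+\sum_{s<t}r(h_s),\qquad X_t=u(h_t)-\Gamma_t.
$$
The test is $Y=\{\max_t\Gamma_t>\Lambda\}$, which needs $O(m)$ values of $u$. Direct substitution gives
$$
X_{t+1}-X_t=(1-\sigma(h_t))\big(u(h_{t+1})-Bu(h_t)\big).
$$
This increment is zero at the player's nodes and has mean zero at chance nodes. So $X$ is a martingale under *every* strategy, with $X_0=u(\varnothing)$.

*The value of $\hat\pi$.* Taking expectations under $\hat\pi$,
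$$
u(\varnothing)=\beta\,\mathbb E^{\hat\pi}\varphi-\mathrm{KL}(\hat\pi\|q)-\mathbb E^{\hat\pi}\Sigma r\le\beta\,\mathbb E^{\hat\pi}\varphi+\gamma. \tag{6}
$$

*Other strategies.* Let $\tau$ be the first $t$ with $\Gamma_t>\Lambda$, or $m$ if there is none. There are three cases.

- Outside $Y$, we have $X_\tau=\beta\varphi-\Gamma_m\ge\beta\varphi-\Lambda$.
- On $Y$, if $h_{\tau-1}$ belongs to the player, then $X_\tau=X_{\tau-1}\ge-7\eta\beta-\Lambda$.
- On $Y$, if $h_{\tau-1}$ is a chance node, then $X_\tau=u(h_\tau)-\Gamma_{\tau-1}-r(h_{\tau-1})\ge-7\eta\beta-\Lambda-\gamma$.

In every case, $\beta\varphi\mathbf 1_{Y^c}\le X_\tau+\Lambda+\gamma+7\eta\beta$. Optional stopping and (6) give
$$
\mathbb E^\pi[\varphi\mathbf 1_{Y^c}]\le\mathbb E^{\hat\pi}\varphi+\frac{\Lambda+2\gamma}\beta+7\eta\le\mathbb E^{\hat\pi}\varphi+\theta.
$$

*The probability of $Y$.* Under $q$, the process $a_t$ is a nonnegative martingale with mean one. Hence $q(\max_ta_t>2/\theta)\le\theta/2$.

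Let $S=\Sigma|r|$. Since $q$ is itself a strategy, $\mathbb E^qX_m=u(\varnothing)$. Together with (6), this gives
$$
\mathrm{KL}(q\|\hat\pi)=u(\varnothing)-\beta\,\mathbb E^q\varphi+\mathbb E^q\Sigma r\le\beta+1+\mathbb E^qS.
$$
By Lemma 2, $\mathbb E^qS\le2\gamma(\beta+2+\mathbb E^qS)$. Therefore $\mathbb E^qS\le4\gamma(\beta+2)\le\theta/2$, and $q(S>1)\le\theta/2$. A path with $\max_ta_t\le2/\theta$ and $S\le1$ lies outside $Y$. Thus $q(Y)\le\theta$. ∎

## 6. Proof of main result for zero knowledge (Theorem 1)

We prove a stronger statement, which applies to one language and one instance at a time.

**Proposition 1.** Let $L$ have a protocol satisfying Assumption 1. There is an efficient family $\{F_x\}$ such that, for every polynomial $p$, there are polynomial-size probabilistic circuits $\mathrm{Dec}$ with the following properties. For all sufficiently long $x$ and all circuits $I$ of size at most $p(n)$:

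(i) If $x\notin L$, then $\mathrm{Dec}(x,I)$ rejects with probability at least $\frac23$.

(ii) If $x\in L$ and $I$ inverts $F_x$ with probability at least $1/p(n)$, then $\mathrm{Dec}(x,I)$ accepts with probability at least $\frac23$.

*Proof of Proposition 1.* Apply Lemma 1 to the law of $\mathrm{Sim}(x)$, with $\xi=\delta/8$. This defines $F_x$, and from $I$ it produces a model $q$ on views. The prover's bits belong to the player. The verifier's messages and its $\ell$ coins, which come last, belong to chance.

For a strategy $\pi$ and a view $\omega$, let $\pi_{\mathsf P}(\omega)$ be the product of the transition probabilities at the prover's positions. Let $q_{\mathsf C}(\omega)$ be the corresponding product for $q$ at the chance positions. Let $V(\omega)=2^{-\ell}$ if the verifier's messages in $\omega$ are those dictated by its coins and the prover's messages, and let $V(\omega)=0$ otherwise.

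A strategy is a legitimate prover, since its moves depend only on the transcript so far. Conversely, every prover, including the honest one, induces a strategy through its conditional next-bit probabilities. A strategy $\pi$ generates the view $\omega$ with probability
$$
\pi_{\mathsf P}(\omega)V(\omega)\ \text{ against the true verifier},\qquad\pi_{\mathsf P}(\omega)q_{\mathsf C}(\omega)\ \text{ in the model}.
$$
The ratio $D=V/q_{\mathsf C}$ is efficiently computable and does not depend on $\pi$. Taking $\pi=q$ shows that $\mathbb E^qD=1$. Set
$$
K=8/\delta,\qquad\theta=\delta/(8K),\qquad\varphi=\frac DK\,\mathbf 1\{D\le K\}\,\mathbf 1\{\text{the view is accepting}\}.
$$
Obtain $\hat\pi$ and $Y$ from Theorem 4. Under either case of Assumption 1, both have polynomial-size circuits once the seeds are fixed.

Let $\alpha$ be the probability that the true verifier accepts $\hat\pi$. The circuit $\mathrm{Dec}$ estimates $\alpha$ to within $\delta/8$, with confidence $.99$, by running the protocol repeatedly. It accepts if the estimate exceeds $\epsilon_s+\delta/4$.

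If $x\notin L$, soundness gives $\alpha\le\epsilon_s$ for every choice of $I$ and the seeds. This proves (i).

In case (ii), both (1) and (5) hold with probability at least $.98$. Fix such seeds, and let $Y'=Y\cup\{D>K\}$. Then $q(Y')\le\theta+1/K\le\delta/4$, so the simulated view lies in $Y'$ with probability at most $3\delta/8$. Membership in $Y'$ is decided by a polynomial-size circuit. By zero knowledge, the honest view lies in $Y'$ with probability at most $\epsilon_z+3\delta/8$.

Writing $\pi^*$ for the honest strategy, we obtain
$$
\begin{aligned}
1-\epsilon_c-\epsilon_z-\tfrac{3\delta}8&\le\Pr[\text{the honest view is accepting and outside }Y']\\
&=K\,\mathbb E^{\pi^*}[\varphi\mathbf 1_{Y^c}]\\
&\le K\,\mathbb E^{\hat\pi}[\varphi]+K\theta\ \le\ \alpha+\tfrac\delta8.
\end{aligned}
$$
Hence $\alpha\ge\epsilon_s+\delta/2$, and $\mathrm{Dec}$ accepts with probability at least $.97$ overall. ∎

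Theorem 1 follows from two applications of Proposition 1, by the argument of Hirahara and Nanashima. Appendix 9.4 gives that deduction in full.

## 7. Proof of main result for coin flipping (Theorem 2)

*Proof of Theorem 2.* Append the output of $\mathsf A$ to the transcript, as a final bit that belongs to $\mathsf A$ and is never actually sent. Call this bit $\chi$, and let $m$ now include it. Let $\mu$ be the law of the honest transcript.

Given a transcript prefix, an honest party's coins are uniform among those consistent with its own bits, whatever the other party does. This has two consequences. On prefixes of positive $\mu$-probability, its next bit has law $\mu(\cdot\mid h)$. And if the full transcript has positive $\mu$-probability, its output is $\chi$.

Put $\beta=\lceil4\ln(3/\epsilon)\rceil$. Apply Lemma 1 with $x=1^n$ and an inverse polynomial $\xi\le\epsilon^4/(240(m+1)^2)$. Suppose that $F_{1^n}$, extended to all input lengths by padding, is not one-way. Then for infinitely many $n$ there is a polynomial-size model $q$ satisfying (1). Fix such an $n$.

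Label the nodes of $\mathsf A$ with $+1$ and those of $\mathsf B$ with $-1$. Apply Theorem 3 with $\varphi=\chi$, $\eta=\frac1{32}$ and $J=32\beta=O(\lambda)$, and fix a seed for which its conclusions hold. The transitions $\pi=\pi_u$ can be computed in size $\mathrm{poly}(n)(m\lambda)^{O(\lambda)}$.

*The attack in the model.* Let $a(\omega)$ and $b(\omega)$ be the products of the ratios $\pi(c\mid h)/q(c\mid h)$ over the moves of $\mathsf A$ and of $\mathsf B$, respectively. Then $\pi=abq$ as laws on leaves. Telescoping $u$ along the path gives
$$
\ln a-\ln b=\beta\chi-u(\varnothing)-\Sigma r_u. \tag{7}
$$
Since $6\eta^2\le\frac12$, Lemma 2 gives $\mathbb E^\pi e^{\Sigma|r_u|}\le2$.

Suppose first that $u(\varnothing)\ge\beta/2$. Using $a^2q=(a/b)\pi$ and (7),
$$
\mathbb E^q\big[a^2\mathbf 1\{\chi=0\}\big]\le2e^{-\beta/2},\qquad\mathbb E^q[a^2]\le2e^{\beta/2}\le30/\epsilon^2. \tag{8}
$$
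Let the attacker play $\mathsf A$ according to $\pi$. If $\mathsf B$ followed $q$, the transcript would have law $\nu'=aq$. By Cauchy–Schwarz,
$$\nu'(\chi=0)\le\sqrt2\,e^{-\beta/4}<\epsilon/2.$$

*The attack on the protocol.* Let $\nu$ be the law of the transcript against the true $\mathsf B$. At a position $t+1$ of $\mathsf B$, let $\Delta_t(h_t)\in[0,1]$ be the absolute difference between its true next-bit probability and that of $q$. (Define the former arbitrarily on prefixes that $\mathsf B$ cannot produce.) At the other positions, put $\Delta_t=0$. By (1),
$$\mathbb E^q\Delta_t\le\mathbb E^\mu\Delta_t+\xi\le2\xi.$$
Couple the two executions until they first differ. By Cauchy–Schwarz and (8),
$$
\mathrm{TV}(\nu,\nu')\le\sum_t\mathbb E^q[a\Delta_t]\le m\sqrt{60\xi}/\epsilon.
$$
The transcripts outside the support of $\mu$ have $q$-probability at most $\xi$, so their $\nu'$-probability is at most $\sqrt{30\xi}/\epsilon$. The probability that $\mathsf B$ fails to output 1 is therefore less than
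$$\epsilon/2+(m+1)\sqrt{60\xi}/\epsilon\le\epsilon.$$

If instead $u(\varnothing)<\beta/2$, then (7) gives (8) with $b$ in place of $a$ and $\{\chi=1\}$ in place of $\{\chi=0\}$. The same argument yields an attacker playing $\mathsf B$.

Thus, for infinitely many $n$, one of the parties obtains its preferred outcome with probability above $1-\epsilon$. This contradicts security when $c_0$ is large enough. ∎

## 8. Conclusion

We showed that zero knowledge for NP with any nontrivial constant errors implies one-way functions under worst-case hardness, regardless of rounds or private coins. We also reduced the recursion depth of generic coin-flipping attacks from roughly $1/\epsilon$ to $O(\log(1/\epsilon))$. Both results come from evaluating a short iteration on the transcript tree only at the nodes an attacker needs. Natural next questions are: (1) whether Theorem 4 holds with depth polylogarithmic in $1/\theta$; (2) whether the superpolynomial security in Theorem 2 is necessary for black-box reductions; and (3) whether the method extends to protocols with quantum messages.

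## 9. Technical appendix

### 9.1. Proof of Lemma 1

Pad $m$ to a power of two. Let $g_x(s,t)$ consist of $t\in\{0,\dots,m-1\}$ and the first $t$ bits produced by the sampler on coins $s$. Apply Fact 1 with accuracy $\xi'=\xi/(200m)$.

Given a prefix $h$, run the resulting algorithm to obtain coins $s'$, and read bit $|h|+1$ of the sampler's output on $s'$. Treat malformed outputs as 0. Let $\tilde q(h)$ be the probability that this bit is 1. If $I$ inverts $F_x$ as assumed, Fact 1 gives
$$\sum_t\mathbb E^\mu\big|\tilde q(h_t)-\mu(1\mid h_t)\big|\le m\xi'.$$

Draw $N$ random tapes for this experiment, once, and use them for every $h$. If $N_1(h)$ of the runs return 1, set $q(1\mid h)=(N_1(h)+1)/(N+2)$. This defines a model for every $I$.

For each $h$, the expectation of $|q(1\mid h)-\tilde q(h)|$ over the tapes is at most $2/\sqrt N$. With $N\ge(400m/\xi)^2$, the sum in (1) has expectation at most $\xi/100$. Markov's inequality gives the second inequality in (1). The first follows by coupling $\mu$ and $q$ bit by bit. ∎

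### 9.2. Proof of Lemma 2

Let $w_t$ be the value of $|w|$ at the $t$-th node of the path. For every positive integer $k$,
$$S^k\le k!\sum_{t_1\le\dots\le t_k}w_{t_1}\cdots w_{t_k}.$$
Conditionally on the path up to time $t_{k-1}$, the sum over $t_k$ has expectation at most $\gamma$. Repeating this step gives $\mathbb E_h^\pi S^k\le k!\,\gamma^k$. The case $k=2$ is the first claim, and summing the exponential series gives the second. The third follows from the entropy inequality $\mathbb E^\nu f\le\mathrm{KL}(\nu\|\pi)+\ln\mathbb E^\pi e^f$ with $f=S/(2\gamma)$. ∎

### 9.3. Proof of the second bound in Theorem 4

We define a function $W$ at block boundaries by backward recursion, with $W=\varphi$ on the leaves. At a node $h$ that starts a block, draw $N$ independent completions of that block from $q$. Each block uses its own random array, shared among its nodes.

- For a chance block, $W(h)$ is the average of $W$ over the completions.
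- For a player's block, $W(h)$ is their maximum, and $\hat\pi$ sends a maximizing completion.

Let $Y$ contain the paths on which some player's block leads from $h$ to a node $h'$ with $W(h')>W(h)$.

Condition on the arrays of the later blocks. By symmetry, a fresh completion from $q$ strictly beats all $N$ samples with probability at most $1/(N+1)$. So the expectation of $q(Y)$ is at most $k/(N+1)$. Take $N=\mathrm{poly}(m,1/\theta)$ large enough. Markov's inequality, Hoeffding's inequality and a union bound over nodes then show that, with probability at least $.99$, we have $q(Y)\le\theta$ and every chance average is within $\theta/(2k)$ of the corresponding $q$-expectation of $W$.

On this event, each move of the player either places the path in $Y$ or does not increase $W$, and each move of $\hat\pi$ preserves $W$. Since $W\ge0$, backward induction gives
$$
\mathbb E^\pi[\varphi\mathbf 1_{Y^c}]\le W(\varnothing)+\theta/2\quad\text{for every }\pi,\qquad\mathbb E^{\hat\pi}\varphi\ge W(\varnothing)-\theta/2.
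$$
This is (5). One value of $W$ costs $N^k\,\mathrm{poly}(m)$ operations and evaluations. ∎

### 9.4. Proof of Theorem 1 from Proposition 1

Choose $L\in\mathrm{NP}\setminus\mathrm{ioP/poly}$. Let $\{F_x\}$ be its family from Proposition 1, and let $\{G_x\}$ be given by Fact 2. Define the NP language
$$
L'=\{(1^n,z):z=G_x(s)\text{ for some }x\in\{0,1\}^n\text{ and some }s\}.
$$
At most a $2^{-n}$ fraction of the strings $z\in\{0,1\}^{\ell(n)+2n}$ have $(1^n,z)\in L'$. We suppress $1^n$ from now on. Let $\{F'_z\}$ be the family that Proposition 1 assigns to $L'$. We claim that
$$f(z,w)=(z,F'_z(w)),$$
extended to all input lengths by padding, is one-way.

Suppose not. Then for some polynomial $p$ and infinitely many $n$, a polynomial-size circuit $I$ inverts $f$ with probability at least $1/p$, where $p=p(n)$. Let $I_z$ be the induced inverter for $F'_z$. Call $z$ *good* if $I_z$ succeeds with probability at least $1/(2p)$. At least a $1/(2p)$ fraction of all $z$ are good.

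Consider the following test $T(z)$. It estimates the success probability of $I_z$ to within $1/(16p)$, with failure probability at most $2^{-n}$. It outputs 1 exactly when the estimate is at least $3/(8p)$ and a majority of $O(n)$ runs of $\mathrm{Dec}(z,I_z)$ reject. Here $\mathrm{Dec}$ is the circuit for $L'$, chosen for a polynomial exceeding both $4p$ and the size of $I_z$.

- Let $z\in L'$. If $I_z$ succeeds with probability below $1/(4p)$, the first condition fails except with probability $2^{-n}$. Otherwise, by Proposition 1(ii), the second condition fails except with probability $2^{-n}$. Thus $\Pr[T(z)=1]\le2^{-n}$.
- Let $z\notin L'$ be good. By Proposition 1(i), $\Pr[T(z)=1]\ge1-2^{1-n}$.

For large $n$, the single circuit $T$ therefore distinguishes the output of $G_x$ from uniform with advantage at least $1/(3p)$, for *every* $x\in\{0,1\}^n$. Fact 2 gives a polynomial-size circuit that, given $x$, inverts $F_x$ with inverse-polynomial probability. Proposition 1 then decides $L$ on all inputs of length $n$ with error at most $\frac13$. Amplifying and fixing the randomness gives a deterministic polynomial-size circuit. This holds for infinitely many $n$, contradicting the choice of $L$. ∎
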